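\documentclass{article}
\usepackage{amsfonts,amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\K{{\cal K}}
\def\Rad{{\cal R}}
\def\Area{\mathop{\rm Area}}
\begin{document}

\title{Floquet spectra and minimal tori of least area in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this paper we find the minimal torus of least area in round spheres of
all dimensions. We prove (Theorem \ref{main}) that

{\sl the area of a minimal torus in the unit sphere $S^n$ is at least
$2\pi^2$, with equality only for the Clifford torus in a great three-sphere.}

The Willmore functional of a minimal surface in $S^n$ equals its area, so this
is the Willmore conjecture for minimal tori in arbitrary codimension.
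For $n=3$ it follows from the theorem of Marques and Neves \cite{MN} and also
from the theorem of Brendle \cite{Br}, which we use. Both proofs work with
hypersurfaces, and to our knowledge the question has been open for every
$n \geq 4$. The topology of the surface has to play a role here, because the
Veronese surface in $S^4$ has area $6\pi < 2\pi^2$.
Earlier results are discussed in 4.3. We make no claim about the Willmore
conjecture for tori which are not minimal.

By the same method we prove (Theorem \ref{legendre}) that

{\sl the area of a minimal Legendrian torus in $S^5$ is at least
$4\pi^2/\sqrt{3}$, with equality only for the equilateral torus.}

In other words, the Harvey--Lawson cone has the least density among special
Lagrangian cones over tori in $\C^3$. It follows that the Clifford torus has
the least area among minimal Lagrangian tori in $\C P^2$. This is the case of
minimal Lagrangian tori in the conjectures of Montiel and Urbano \cite{MU} and
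of Ma, Mironov, and Zuo \cite{MMZ}.

The idea which we apply is due to Taimanov \cite{Ta}. He studies a torus in
$\R^3$ or $S^3$ through the zero-level Floquet spectrum of the periodic
operator whose kernel generates the torus. This spectrum is the zero set of a
Keldysh determinant, and for a minimal torus in $S^3$ it contains the spectral
curve of Hitchin \cite{Hi}.

The operator in \cite{Ta} is a Dirac operator. For a minimal torus
$f:\C/\Lambda \to S^n$ we take instead the operator
$$
L = -\Delta - u \ \ \ \ \mbox{with $u = |f_x|^2+|f_y|^2$},
$$
which annihilates the components of $f$. Its Floquet spectrum was studied, for
harmonic maps, by Krichever and Nekrasov \cite{KN}. We look at the solutions of
$L\psi=0$ with positive real multipliers. A conservation law shows that they
come in pairs, and hence the determinant does not change sign on the way from
the trivial multiplier to infinity. At infinity the sign is that of the zero
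potential. Near the trivial multiplier it is governed by the number $k$ of
negative eigenvalues of $L$ on the torus. This gives a parity law for $k$.

On the other hand, a heat kernel estimate shows that $k+\dim\ker L \leq 7$ if
the area does not exceed $2\pi^2$. Apart from flat tori and tori in $S^3$, this
leaves only tori in $S^4$ with $k=2$. For them the parity law fixes the sign of
an effective mass, and from this sign we deduce that $u$ depends on one
variable. An ordinary differential equation then finishes the proof.

The sections of the paper have the following contents.

In section 2 we collect the equations and conservation laws of a minimal torus.

In section 3 we study the real part of the Floquet spectrum and prove the
parity law.

In section 4 we bound the area of any closed minimal surface by means of its
small eigenvalues and review earlier work.

In section 5 we treat tori in $S^4$ with $k=2$.

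In section 6 we prove the two results stated above.

\section{The Schr\"odinger operator of a minimal torus}

\subsection{Basic equations}

Let $T^2=\C/\Lambda$, $z=x+iy$, $\partial=\partial/\partial z$, and
$\Delta=\partial_x^2+\partial_y^2$. Unless stated otherwise, integrals are
taken over $T^2$ with respect to $dx\,dy$. For $c\in\C=\R^2$ we denote by
$\partial_c$ the real derivative along $c$ and put
$\ell_c(z)={\rm Re}\,(\bar{c}z)$. The scalar product $\langle\ ,\ \rangle$ of
$\R^{n+1}$ is extended bilinearly to $\C^{n+1}$, and
$p\wedge q=pq^{\top}-qp^{\top}$.

A minimal torus is an immersion $f:T^2\to S^n\subset\R^{n+1}$ such that
\begin{equation}
\langle f_z,f_z\rangle=0, \ \ \ \ Lf=0, \ \ \ \
\mbox{where $L=-\Delta-u$, \ $u=|f_x|^2+|f_y|^2$}.
\label{basic}
\end{equation}
It is real-analytic, its metric is $\frac{1}{2}u\,dz\,d\bar{z}$, and its area is
$\frac{1}{2}\int u$. Branch points will be allowed only in Theorem \ref{main}.

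Denote by $\K$ the space of real periodic solutions of $L\psi=0$ and put
$$
Q(\chi)=\int\left(|\nabla\chi|^2-u|\chi|^2\right)
$$
for scalar or vector functions $\chi$ on $T^2$.

\begin{definition}
The index $k$ of a torus is the number of negative eigenvalues of $L$ on $T^2$,
and its nullity is $\nu=\dim\K$. A torus is full if the components of $f$ are
linearly independent, and saturated if they form a basis of $\K$.
\end{definition}

Thus $k$ is the number of eigenvalues of the Laplace--Beltrami operator which
are less than $2$, the zero eigenvalue included, and $\nu$ is the multiplicity
of the eigenvalue $2$. In particular $k\geq 1$. This is not the Morse index of
the area.

We recall some standard facts on the products
$g_{ij}=\langle\partial^if,\partial^jf\rangle$ (see \cite{BPW}).
We have $\partial g_{ij}=g_{i+1,j}+g_{i,j+1}$. So if the products with
$i+j=r-1$ are constant, then those with $i+j=r$ agree up to alternating signs,
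and for odd $r$ they vanish by symmetry.

Say that the torus has {\it order} $m$ if $m$ is the least positive integer for
which $g_{mm}\not\equiv 0$. By (\ref{basic}), $m\geq 2$, and
\begin{equation}
g_{ij}=0 \ \ \mbox{for $0<i+j<2m$}, \ \ \ \
g_{ij}=\pm g_{mm} \ \ \mbox{for $i+j=2m$}.
\label{gram}
\end{equation}
Since $\bar{\partial}\partial^mf$ is a combination of
$f,\dots,\partial^{m-1}f$, the function $g_{mm}$ is holomorphic, and hence it is
a nonzero constant. By (\ref{gram}), the vectors
$f,\partial f,\dots,\partial^{2m-1}f$ have a nondegenerate Gram matrix, and
they are linearly independent at every point.

{\sl Examples.}

{\sl 1) The Clifford torus} is $\{|w_1|^2=|w_2|^2=1/2\}\subset S^3\subset\C^2$.
It has $k=1$, $\nu=4$, and area $2\pi^2=19.739\dots$

{\sl 2) The equilateral torus} is
$$
\{|w_1|^2=|w_2|^2=|w_3|^2=1/3,\ w_1w_2w_3>0\}\subset S^5\subset\C^3.
$$
It has $k=1$, $\nu=6$, and area $4\pi^2/\sqrt{3}=22.79\dots$ It is the link of
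the Harvey--Lawson cone.

\subsection{Conservation laws and flux forms}

Let $p$ and $q$ be real solutions of $L\psi=0$ on $\C$, not necessarily
periodic. With $\ast dx=dy$ and $\ast dy=-dx$, the form
$p\ast dq-q\ast dp$ is closed. Let $\tau_{pq}$ be a primitive of it, so that
\begin{equation}
\partial_{ic}\tau_{pq}=p\,\partial_cq-q\,\partial_cp, \ \ \ \
\partial\tau_{pq}=-i(pq_z-qp_z).
\label{tau}
\end{equation}
Put $\{p,q\}=p_xq_y-p_yq_x$. For any three solutions we read off from
(\ref{tau}) that
\begin{equation}
\Delta\tau_{pq}=-2\{p,q\}, \ \ \ \
\nabla r\cdot\nabla\tau_{pq}=p\{q,r\}-q\{p,r\},
\label{rules}
\end{equation}
\begin{equation}
p\,d\tau_{qr}+q\,d\tau_{rp}+r\,d\tau_{pq}=0.
\label{cyclic}
\end{equation}

\begin{lemma}
\label{conservation}
Let $\psi$ be a real solution and let $\Theta:\C\to\R^{n+1}$ satisfy
\begin{equation}
d\Theta=f\ast d\psi-\psi\ast df.
\label{Theta}
\end{equation}
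Then $\langle f,\Theta\rangle$ is also a solution. If
$\langle f,\Theta\rangle=\beta\psi$ with a real constant $\beta$, then
$|\Theta|^2+\psi^2$ is constant.
\end{lemma}

{\sl Proof.}
By (\ref{rules}), both $\sum f_j\Delta\Theta_j$ and
$\sum\nabla f_j\cdot\nabla\Theta_j$ are multiples of
$\sum f_j\{f_j,\psi\}=\frac{1}{2}\{|f|^2,\psi\}=0$. Hence
$\Delta\langle f,\Theta\rangle=\langle\Delta f,\Theta\rangle
=-u\langle f,\Theta\rangle$.

Differentiating $\langle f,\Theta\rangle=\beta\psi$ we get
$\langle df,\Theta\rangle=\beta\,d\psi-\ast d\psi$, and so
$\langle\ast df,\Theta\rangle=\beta\ast d\psi+d\psi$. Now (\ref{Theta}) gives
$\langle\Theta,d\Theta\rangle=-\psi\,d\psi$, and the lemma follows.

The second statement is the form in which we use the unitarity, on the unit
circle, of the family of flat connections of a harmonic map \cite{Po,Hi}.

\begin{definition}
The flux forms of a torus are the skew-symmetric forms
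$$
B_c(p,q)=\int p\,\partial_cq, \ \ \ \ p,q\in\K, \ \ c\in\C.
$$
Their common kernel $\Rad\subset\K$ is called the radical.
\end{definition}

By (\ref{tau}), for $p,q\in\K$ the function $\tau_{pq}$ is periodic if and only
if $B_c(p,q)=0$ for all $c$.

Let $\Omega$ be a skew-symmetric matrix function on $\C$ with
$d\Omega=(\ast df)\wedge f$. For $a=\langle e,f\rangle$ and
$b=\langle e',f\rangle$ we may take $\tau_{ab}=\langle e',\Omega e\rangle$.
Denote by $P_c$ the mean value of the periodic function $\partial_c\Omega$. Then
\begin{equation}
\Omega(z+\gamma)=\Omega(z)+P_{\gamma} \ \ \ (\gamma\in\Lambda), \ \ \ \
B_c(a,b)=\frac{1}{2}\langle e',P_{ic}e\rangle\int 1.
\label{periods}
\end{equation}

\begin{lemma}
\label{generic}
For a saturated torus, $\ker B_c=\Rad$ for all $c$ outside finitely many lines.
\end{lemma}

{\sl Proof.}
We have $\Omega_x=-f_y\wedge f$ and $\Omega_y=f_x\wedge f$. Therefore
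$[\Omega_x,\Omega_y]=f_y\wedge f_x$, which has mean value zero.
Write $\Omega=xP_1+yP_i+\Omega^0$ with $\Omega^0$ periodic. Integration by parts
gives $\int[\Omega^0_x,\Omega^0_y]=0$, and we conclude that $[P_1,P_i]=0$.

Hence $\R^{n+1}$ is the orthogonal sum of the common kernel of the matrices
$P_c$ and of invariant planes. On each plane $P_c$ is the rotation by $\pi/2$
multiplied by a nonzero linear function of $c$. By (\ref{periods}) this gives
the lemma.

\subsection{The radical}

\begin{lemma}
\label{radical}
Let a saturated torus in $S^n$ have order $m$. If $n=2m-1$, then $\Rad=0$.
If $n=2m$, then $\dim\Rad=1$.
\end{lemma}

{\sl Proof.}
Let $a=\langle e,f\rangle\in\Rad$. The function $\Theta$ defined by
(\ref{Theta}) with $\psi=a$ is periodic, and so
$\langle f,\Theta\rangle\in\K$ by Lemma \ref{conservation}. The torus is
saturated, so after adding a constant vector to $\Theta$ we have
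$\langle f,\Theta\rangle=0$. Put
$$
Y=\Theta-i(e-af).
$$
Then $\langle Y,f\rangle=0$ and, by (\ref{tau}), $Y_z=2iaf_z$. Hence
$$
\langle Y,\partial^{j+1}f\rangle=
\partial\langle Y,\partial^jf\rangle-2ia\,g_{1j},
$$
and (\ref{gram}) gives
\begin{equation}
\langle Y,\partial^jf\rangle=0 \ \ \mbox{for $j\leq 2m-1$}, \ \ \ \
\langle Y,\partial^{2m}f\rangle=\pm 2ia\,g_{mm}.
\label{Y}
\end{equation}

If $n=2m-1$, then $Y=0$. So $e=af$, which is possible only for $e=0$.

Let $n=2m$. The dimension of $\K$ is odd, so $\Rad\neq 0$ by Lemma
\ref{generic}. Suppose that $\dim\Rad\geq 2$. Take a point and nonzero elements
$a_1,a_2\in\Rad$ such that $a_1\neq 0$ and $a_2=0$ at this point.
By the first part of (\ref{Y}), the corresponding vectors $Y_1$ and $Y_2$ at
this point lie in one complex line. By the second part, the functional
$\langle\,\cdot\,,\partial^{2m}f\rangle$ vanishes on $Y_2$ and not on $Y_1$.
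Hence $Y_2=0$. But the imaginary part of $Y_2$ is $-e_2\neq 0$.
This contradiction completes the proof.

\section{The Floquet spectrum of a minimal torus}

\subsection{Floquet functions and the determinant}

A Floquet function is a nonzero solution of $L\psi=0$ such that
$\psi(z+\gamma)=\mu(\gamma)\psi(z)$ for $\gamma\in\Lambda$. The multipliers $\mu$
of such functions form the Floquet spectrum. As in \cite{Ku,Ta}, we describe it
by a determinant. We need only the multipliers $\mu=e^{s\ell}$, where $s$ is
real, $\ell=\ell_c$, and $c$ is a fixed nonzero vector of $\Lambda$.

Consider on $T^2$ the polynomial pencil
$$
L_s=e^{-s\ell}Le^{s\ell}=L-2s\partial_c-s^2|c|^2.
$$
We have $L_s(1-\Delta)^{-1}=1+K(s)$, where $K(s)$ has order $-1$ and so belongs
to the Schatten class with exponent $3$. For an operator $K$ of this class with
eigenvalues $\kappa_j$ the regularized determinant is
$$
{\det}_3(1+K)=\prod(1+\kappa_j)e^{-\kappa_j+\kappa_j^2/2}.
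$$
Put $D(s)=\det_3(1+K(s))$. We use the following standard facts
\cite{GK,GS,Ke}:

1) $\det_3(1+K)$ is analytic in $K$, is real for real operators, and vanishes
exactly when $1+K$ is not invertible;

2) on real invertible operators its sign is multiplicative, and for $K$ of
finite rank it is the sign of the ordinary determinant;

3) if $D\not\equiv 0$, then the order of the zero of $D$ at $s$ equals the
Keldysh multiplicity of $s$. This is the dimension of the space of solutions of
$L_{d/dt}\varphi=0$ of the form $\varphi(t)=e^{st}\sum t^jp_j$, where the sum is
finite and the $p_j$ are functions on $T^2$.

The functions $p_j$ in 3) are smooth by ellipticity. For real $s$ denote by
${\cal P}_s$ the space of finite sums
$$
\psi=e^{s\ell}\sum\ell^jp_j
$$
with real smooth periodic $p_j$. The coefficients $p_j$ are determined by $\psi$.
Differentiating the identity $L(e^{s\ell}p)=e^{s\ell}L_sp$ in $s$, we see that
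the substitution $t=\ell$ turns $L_{d/dt}$ into $L$. Therefore
\begin{equation}
{\rm ord}_s\,D=\dim_{\R}\{\psi\in{\cal P}_s:\ L\psi=0\}.
\label{order}
\end{equation}

\begin{proposition}
\label{infinity}
There is $s>0$ such that $D(s)<0$.
\end{proposition}

{\sl Proof.}
We compare with the zero potential by the argument of Thomas \cite{Th}.
Let $\Lambda^{\ast}$ consist of all $p$ such that $p\cdot\gamma\in 2\pi\Z$ for
$\gamma\in\Lambda$. For $u=0$ the operator $L_s$ is diagonal in the Fourier
basis, with the eigenvalues
$$
|p|^2-s^2|c|^2-2is\,c\cdot p, \ \ \ \ p\in\Lambda^{\ast}.
$$
If $c\cdot p\neq 0$, then the modulus of this number is at least $4\pi s$. The
remaining $p$ are the integer multiples of some vector $p_0$. If
$s|c|=(l+\frac{1}{2})|p_0|$ with a positive integer $l$, then for these $p$ the
modulus is at least $l|p_0|^2$.

Take $l$ so large that all these moduli exceed $\max u$. Then $L_s$ is
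invertible for each of the potentials $\theta u$, $0\leq\theta\leq 1$. So $D(s)$
has the same sign as for $u=0$. For $u=0$ the factors of the determinant which
correspond to $p$ and $-p$ are complex conjugate, and the factor with $p=0$ is
negative. Hence $D(s)<0$.

\subsection{Real multipliers}

\begin{proposition}
\label{even}
Every real zero $s\neq 0$ of $D$ has even order.
\end{proposition}

{\sl Proof.}
The operator $\partial_c+s|c|^2$ is invertible on smooth periodic functions.
By induction on the degree in $\ell$, the operator $\partial_c$ is bijective on
${\cal P}_s$. Therefore a closed $1$-form $\omega$ with coefficients in
${\cal P}_s$ has a unique primitive in ${\cal P}_s$. Indeed, put
$\Theta=\partial_c^{-1}\omega(c)$. Then
$\partial_c(\partial_v\Theta-\omega(v))=0$ for every $v$, and so
$d\Theta=\omega$.

Let ${\cal E}$ be the space of solutions in (\ref{order}). For
$\psi\in{\cal E}$ take the solution $\Theta$ of (\ref{Theta}) whose components
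lie in ${\cal P}_s$. By Lemma \ref{conservation}, the mapping
$\psi\mapsto\langle f,\Theta\rangle$ is a linear operator on the real space
${\cal E}$.

If $\dim{\cal E}$ is odd, this operator has a real eigenvector $\psi\neq 0$.
By the same lemma, $|\Theta|^2+\psi^2$ is constant. It tends to zero as
$s\ell\to-\infty$, and hence $\psi=0$. So $\dim{\cal E}$ is even, as claimed.

The two propositions together give
\begin{equation}
D(s)<0 \ \ \ \ \mbox{for all small $s>0$}.
\label{sign}
\end{equation}

\subsection{The parity of the index}

Let $a\in\Rad$. For every $c\in\C$ the function $\partial_ca$ is orthogonal to
$\K$. Hence there is a unique periodic function $\eta_c$, orthogonal to $\K$,
such that
\begin{equation}
L\eta_c=2\partial_ca.
\label{eta}
\end{equation}
We call the quadratic form
$$
M(c)=|c|^2\int a^2-Q(\eta_c)
$$
the {\it mass form} of $a$. It plays the role of the inverse effective mass
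tensor of the band which passes through $a$.

\begin{theorem}
\label{parity}
For a minimal torus in $S^n$ the following holds.

1) If $B_c$ is nondegenerate for some $c$, then the index $k$ is odd.

2) Let $\Rad$ be spanned by one function $a\neq 0$, and let $\ker B_c=\Rad$ for
some $c$. If $k$ is even, then the mass form of $a$ is nonnegative.
\end{theorem}

{\sl Proof.}
In both cases the assumption on $B_c$ holds for all $c$ outside finitely many
lines. Take any such $c$ in $\Lambda$.

Let $\Pi$ be the orthogonal projection of $L_2(T^2)$ onto $\K$. For small $s$
the operator $L_s+\Pi$ is invertible, and
$$
L_s=\left(1-\Pi(L_s+\Pi)^{-1}\right)(L_s+\Pi).
$$
The eigenvalues of $(L+\Pi)(1-\Delta)^{-1}$ are those of the selfadjoint operator
$(1-\Delta)^{-1/2}(L+\Pi)(1-\Delta)^{-1/2}$, and exactly $k$ of them are
negative. So for small $s$ the second factor contributes the sign $(-1)^k$ to
$D(s)$. The determinant of the first factor is that of the operator
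$$
E(s)=1-\Pi(L_s+\Pi)^{-1}\Pi
$$
on $\K$. By (\ref{sign}),
\begin{equation}
(-1)^k\det E(s)<0 \ \ \ \ \mbox{for small $s>0$}.
\label{signE}
\end{equation}
With $G=(L+\Pi)^{-1}$ the Neumann series gives
$$
E(s)=-2s\,\Pi\partial_c\Pi-s^2\left(|c|^2+4\,\Pi\partial_cG\partial_c\Pi\right)
+O(s^3).
$$
The operator $\Pi\partial_c\Pi$ represents $B_c$, and a nondegenerate real
skew-symmetric matrix has a positive determinant. So in the first case
$\det E(s)>0$ for small $s>0$, and $k$ is odd.

In the second case normalize $a$ by $\int a^2=1$ and complete it to an
orthonormal basis of $\K$. The row and the column of $E(s)$ which correspond to
$a$ are $O(s^2)$. Since $\eta_c=2G\partial_ca$, their common entry is
$-s^2M(c)+O(s^3)$. The complementary block is $s$ times a nondegenerate
skew-symmetric matrix, up to $O(s^2)$. Therefore
$$
\det E(s)=-CM(c)s^{\nu+1}+O(s^{\nu+2}) \ \ \ \ \mbox{with $C>0$}.
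$$
For even $k$ the inequality (\ref{signE}) gives $M(c)\geq 0$. The directions of
the admissible vectors $c\in\Lambda$ are dense, so $M\geq 0$ everywhere.
The proof is complete.

{\sl Examples.}
For a flat torus $k$ is the number of points of $\Lambda^{\ast}$ in an open disc
centered at the origin, and it is odd. For the Otsuki tori $O_{p/q}$ in $S^3$
Penskoi found that $k=2p-1$ \cite{Pe}. Their bipolar tori lie in $S^4$ and have
even index \cite{Ka1}.

\section{The area and small eigenvalues}

\subsection{Two inequalities for the spectrum}

In this section $f:\Sigma\to S^n$ is a closed connected immersed minimal surface
of any topology. Let $0=\lambda_0<\lambda_1\leq\dots$ be the eigenvalues of
$-\Delta_{\Sigma}$, let $\phi_j$ be real orthonormal eigenfunctions, and put
$$
Z(t)=\sum e^{-\lambda_jt}, \ \ \ \ R(\lambda)=\sum(\lambda-\lambda_j)_+^2.
$$
Both of the following propositions are known, and we recall their short proofs.

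\begin{proposition}
\label{heat}
{\rm (Cheng, Li, and Yau \cite{CLY})} For $t>0$,
$$
Z(t)\leq\frac{\Area\Sigma}{4\pi}\sum_{l\geq 0}(2l+1)e^{-l(l+1)t}.
$$
\end{proposition}

{\sl Proof.}
Write the heat kernel of $S^2$ as $h(t,r)$, where $r$ is the cosine of the
distance. Then $h_t=(1-r^2)h_{rr}-2rh_r$, and $h_{rr}>0$ because $h_{rr}$ is a
positive multiple of the heat kernel of $S^6$.

Fix $p\in\Sigma$ and put $r=\langle f,f(p)\rangle$. We have
$\Delta_{\Sigma}r=-2r$ and $|\nabla r|^2\leq 1-r^2$. So $w=h(t,r)$ satisfies
$w_t\geq\Delta_{\Sigma}w$. Let $H$ be the heat kernel of $\Sigma$. Then
$\int_{\Sigma}H(t-t',p,\cdot)\,w(t',\cdot)$ is nondecreasing in $t'\in(0,t)$.
Its limit as $t'\to 0$ is at least $H(t,p,p)$, and its limit as $t'\to t$ is
$h(t,1)$. It remains to integrate the inequality $H(t,p,p)\leq h(t,1)$ over
$\Sigma$.

\begin{proposition}
\label{riesz}
{\rm (Cheng and Yang \cite{CY}, Harrell and Stubbe \cite{HS})} The function
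$R(\lambda)/(\lambda+1)^3$ is nondecreasing for $\lambda\geq 0$.
\end{proposition}

{\sl Proof.}
Put $a_{jl}=|\int_{\Sigma}f\phi_j\phi_l|^2$. The two terms on the right of
$$
(-\Delta_{\Sigma}-\lambda_j)(f\phi_j)=2f\phi_j-2\,df(\nabla\phi_j)
$$
are pointwise orthogonal. So the Parseval identity gives
$$
\sum_l(\lambda_l-\lambda_j)a_{jl}=2, \ \ \ \
\sum_l(\lambda_l-\lambda_j)^2a_{jl}=4(\lambda_j+1).
$$
Therefore
\begin{multline*}
\sum_{\lambda_j<\lambda}\left(2(\lambda-\lambda_j)^2-
4(\lambda-\lambda_j)(\lambda_j+1)\right)\\
=\sum_{\lambda_j<\lambda}\sum_l
(\lambda-\lambda_j)(\lambda-\lambda_l)(\lambda_l-\lambda_j)a_{jl}.
\end{multline*}
On the right the terms with $\lambda_l<\lambda$ cancel in pairs and the others
are nonpositive. The left side equals $6R-2(\lambda+1)R'$. Hence
$(\lambda+1)R'\geq 3R$, as required.

\subsection{Surfaces with eight small eigenvalues}

\begin{theorem}
\label{eight}
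If $\lambda_7\leq 2$, then $\Area\Sigma>19.77>2\pi^2$.
\end{theorem}

{\sl Proof.}
We have $R(\lambda)\geq R_0(\lambda)=\lambda^2+7(\lambda-2)_+^2$, and
$R_0(7)=224=\frac{7}{16}\cdot 8^3$. By Proposition \ref{riesz}, for $y\geq 0$,
$$
R(7+y)\geq\frac{7}{16}(8+y)^3=R_0(7+y)+\frac{5}{2}y^2+\frac{7}{16}y^3.
$$
Hence
$$
Z(t)=\frac{t^3}{2}\int_0^{\infty}R(\lambda)e^{-t\lambda}d\lambda\geq
1+7e^{-2t}+\left(\frac{5}{2}+\frac{21}{16t}\right)e^{-7t}.
$$
For $t=1/2$ the right side is
$$
1+7e^{-1}+\frac{41}{8}e^{-7/2}>3.7299,
$$
and the sum in Proposition \ref{heat} is
$$
1+3e^{-1}+5e^{-3}+7e^{-6}+9e^{-10}+\dots<2.3704.
$$
So $\Area\Sigma>4\pi\cdot 3.7299/2.3704>19.77$.

\begin{corollary}
A closed connected immersed minimal surface in $S^n$ of area at most $2\pi^2$
lies in a great sphere of dimension at most five.
\end{corollary}

\subsection{On the least area problem for tori}

Two earlier theorems enter our proofs:

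1) Li and Yau \cite{LY} showed that a closed minimal surface in $S^n$ which is
not embedded has area at least $8\pi$. This is the monotonicity formula for the
cone over the surface, and it applies equally to surfaces with branch points;

2) Brendle \cite{Br} showed that an embedded minimal torus in $S^3$ is congruent
to the Clifford torus.

For arbitrary $n$ the bound $2\pi^2$ was known under restrictions on the
conformal class. Li and Yau \cite{LY} and Montiel and Ros \cite{MR} proved the
Willmore con\-jec\-ture in every codimension for a bounded region of conformal
classes, and Bryant \cite{Bry} studied further the conformal volume on which
these estimates rest. This method cannot reach all classes, because the
conformal volume of a long torus is close to $4\pi$.

Minimal tori with $k=1$ were classified by Montiel and Ros \cite{MR} in $S^3$
and by El Soufi and Ilias \cite{EI} in general. They are the two examples in 2.1.
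Kusner and Wang \cite{KW} showed that the Clifford torus has the least Morse
index among minimal tori in $S^4$.

Proposition \ref{heat} was used in \cite{CLY} to obtain a gap above the volume
of a great sphere. Haskins \cite{Ha} used heat kernel comparison to bound the
area of a minimal Legendrian torus from below in terms of its spectral genus.
We owe to these papers the idea of converting an eigenvalue count into an area
bound.

\section{Tori of index two in the four-sphere}

\subsection{Variations of the potential}

We consider periodic vector functions $V:T^2\to\R^{n+1}$ such that
\begin{equation}
LV=\varphi f
\label{variation}
\end{equation}
with a scalar function $\varphi$. For instance, $V=\partial_vf$ satisfies
(\ref{variation}) with $\varphi=\partial_vu$. Any such $V$ is $Q$-orthogonal to
every vector function which is pointwise orthogonal to $f$. In particular,
\begin{equation}
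Q(V+\partial_vf)=Q(V) \ \ \ \ \mbox{for all $v\in\C$}.
\label{shift}
\end{equation}

For $k=1$ the next lemma is an infinitesimal form of the uniqueness theorem in
\cite{MR}. A related count of negative directions appears in \cite{Ka2}.

\begin{lemma}
\label{count}
Let $w\mapsto V_w$ be a linear mapping of a finite-dimensional real vector space
into the solutions of (\ref{variation}), and let $Q(V_w)\leq 0$ for all $w$.
If the dimension of the space exceeds $(n+1)(k-1)$, then $LV_w=0$ for some
$w\neq 0$.
\end{lemma}

{\sl Proof.}
For $e\in\R^{n+1}$ put $r=\langle e,f\rangle$ and $X_e=e-rf=e^T+e^N$, where
$e^T$ is tangent and $e^N$ is normal to the torus. We have
$\int|\nabla r|^2=\int ur^2$ and, by conformality, $2|\nabla r|^2=u|e^T|^2$.
Therefore
$$
Q(X_e)=\int\left(|\nabla r|^2+ur^2-u|X_e|^2\right)=-\int u|e^N|^2.
$$
If $e^N\equiv 0$, then the Hessian of $r$ in the induced metric is a multiple of
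this metric. The gradient of $r$ is then a holomorphic vector field on the
torus. It has a zero and so vanishes identically. Thus $r$ is constant, $r=0$ by
(\ref{basic}), and $e=0$. We see that $Q(X_e)<0$ for $e\neq 0$.

On vector functions $L$ has $(n+1)k$ negative eigenvalues. So there is a pair
$(e,w)\neq(0,0)$ such that $X_e+V_w$ is orthogonal to all the corresponding
eigenfunctions. Then
$$
0\leq Q(X_e+V_w)=Q(X_e)+Q(V_w)\leq 0.
$$
Hence $e=0$ and $Q(V_w)=0$. As $V_w$ is orthogonal to the negative
eigenfunctions, $LV_w=0$.

\begin{corollary}
\label{flat}
{\rm (\cite{MR,EI})} If $k=1$, then $u$ is constant.
\end{corollary}

To see this, apply the lemma to the real multiples of $f_x$, and then to those
of $f_y$.

\subsection{Variations generated by the radical}

The following variation is the infinitesimal form of the classical double
Moutard transformation $u\to u+2\Delta\log(1-\varepsilon\tau_{ab})$ (see, for
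instance, \cite{TT}), corrected so as to be periodic. The point is that its
energy is given exactly by the mass form.

\begin{proposition}
\label{moutard}
Let $a\in\Rad$ have the mass form $M$. There is a linear mapping $b\mapsto V_b$
of $\K$ into periodic vector functions such that
$$
LV_b=4\{a,b\}f, \ \ \ \ Q(V_b)=-\sum_{j=1}^{n+1}M(c_j),
$$
where $c_j\in\C$ is the mean gradient of $\tau_{bf_j}$.
\end{proposition}

{\sl Proof.}
Let $h$ be a component of $f$. Since $a\in\Rad$, the functions $\tau=\tau_{ab}$
and $\tau_{ah}$ are periodic. Write $\tau_{bh}=\ell_c+\sigma$ with $\sigma$
periodic, and normalize $\tau$, $\tau_{ah}$, and $\sigma$ to have mean value zero.
By (\ref{rules}),
\begin{equation}
L(b\,\tau_{ah}-a\,\tau_{bh})=4\{a,b\}h=-2h\Delta\tau.
\label{W}
\end{equation}
Hence the periodic function $W=b\,\tau_{ah}-a\sigma$ satisfies
\begin{equation}
LW=-2h\Delta\tau-2\partial_ca.
\label{W0}
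\end{equation}
Put $V=W+\eta_c$. By (\ref{eta}) and (\ref{W0}), $LV=4\{a,b\}h$ and
\begin{equation}
Q(V)=-2\int hW\Delta\tau+2\int W\partial_ca+Q(\eta_c).
\label{QV}
\end{equation}

Let us transform the first term. By (\ref{rules}) and (\ref{cyclic}),
$$
2\nabla\tau\cdot\nabla a=a\Delta\tau, \ \ \ \
2\nabla\tau\cdot\nabla b=b\Delta\tau,
$$
\begin{equation}
b\,d\tau_{ah}-a\,d\sigma-h\,d\tau=a\,d\ell_c.
\label{cyc2}
\end{equation}
It follows that
$2\nabla\tau\cdot\nabla W=W\Delta\tau+2h|\nabla\tau|^2+2a\,\partial_c\tau$.
Together with (\ref{W0}) this gives
$$
-L(\tau W)=2W\Delta\tau+h\Delta(\tau^2)+2\partial_c(a\tau).
$$
Multiply this identity by $h$ and integrate. The left side contributes zero, and
(\ref{QV}) becomes
$$
Q(V)=\int h^2\Delta(\tau^2)+Q(\eta_c)+I, \ \ \ \
I=2\int\left(W\partial_ca-a\tau\,\partial_ch\right).
$$

To compute $I$ we substitute from (\ref{tau})
$$
2b\,\partial_ca=\partial_c(ab)-\partial_{ic}\tau, \ \ \ \
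2a\,\partial_ch=\partial_c(ah)+\partial_{ic}\tau_{ah}.
$$
The terms with $\partial_{ic}$ add up to $-\partial_{ic}(\tau\tau_{ah})$, whose
integral is zero. Integrating the others by parts and using (\ref{cyc2}), we get
$$
I=-\int a\left(b\,\partial_c\tau_{ah}-a\,\partial_c\sigma-
h\,\partial_c\tau\right)=-|c|^2\int a^2.
$$
So $Q(V)=\int h^2\Delta(\tau^2)-M(c)$.

Let $V_b$ have as components the functions $V$ constructed for
$h=f_1,\dots,f_{n+1}$. They depend linearly on $b$. Since $\sum f_j^2=1$, the
integrals $\int f_j^2\Delta(\tau^2)$ add up to zero, and we obtain the required
formula.

\subsection{A rigidity lemma}

\begin{lemma}
\label{rigid}
Let $f$ be a full torus of order $2$ in $S^4$. Let $U:\C\to\R^5$ satisfy
\begin{equation}
LU=0, \ \ \ \
\langle U,f\rangle=\langle U_z,f_z\rangle=\langle U_{zz},f_{zz}\rangle=0.
\label{U}
\end{equation}
Then $U=Cf$ with a constant matrix $C$.
\end{lemma}

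{\sl Proof.}
The vectors $f,f_z,f_{\bar{z}},f_{zz}$ are everywhere independent. Otherwise
$f_{zz}$, being orthogonal to $f$ and $f_z$, would be a multiple of $f_z$ at some
point, and $g_{22}$ would vanish there. If their span contained
$f_{\bar{z}\bar{z}}$ at all points, it would be real and preserved by
$\bar{\partial}$. It would then be constant, which contradicts fullness. So on
some open disc the vectors
\begin{equation}
f,\ f_z,\ f_{\bar{z}},\ f_{zz},\ f_{\bar{z}\bar{z}}
\label{frame}
\end{equation}
form a basis. Let $C$ be the real matrix function on this disc which takes them
to the same derivatives of $U$.

For any real vector solution $F$ of $LF=0$ we have
\begin{align*}
\langle F,F_z\rangle&=\tfrac{1}{2}\partial\langle F,F\rangle, &
\langle F_z,F_{\bar{z}}\rangle&=\bar{\partial}\langle F,F_z\rangle+
\tfrac{1}{4}u\langle F,F\rangle,\\
\langle F_z,F_{zz}\rangle&=\tfrac{1}{2}\partial\langle F_z,F_z\rangle, &
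\langle F,F_{zz}\rangle&=\partial\langle F,F_z\rangle-\langle F_z,F_z\rangle,
\end{align*}
\begin{align*}
\langle F_{\bar{z}},F_{zz}\rangle&=\partial\langle F_z,F_{\bar{z}}\rangle+
\tfrac{1}{4}u\langle F,F_z\rangle,\\
\langle F_{\bar{z}\bar{z}},F_{zz}\rangle&=
\bar{\partial}\langle F_{\bar{z}},F_{zz}\rangle+
\tfrac{1}{4}\langle F_{\bar{z}},(uF)_z\rangle.
\end{align*}
These formulas and their conjugates express the Gram matrix of the five
derivatives of $F$ linearly through $\langle F,F\rangle$,
$\langle F_z,F_z\rangle$, $\langle F_{zz},F_{zz}\rangle$ and the conjugate
functions. Apply them to $F=f+\varepsilon U$. By (\ref{U}), the Gram matrix does
not change to first order in $\varepsilon$. This means that $C$ is
skew-symmetric.

Now differentiate in $z$ the equalities which define $C$, and use $Lf=LU=0$.
We find that $C_z$ annihilates $f,f_z,f_{\bar{z}}$, and $f_{\bar{z}\bar{z}}$, that
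is, four of the vectors (\ref{frame}). A skew-symmetric matrix of rank at most one
is zero. So $C_z=0$, and the real matrix $C$ is constant. By analyticity, $U=Cf$
on the whole plane.

\begin{proposition}
\label{independent}
Let $f$ be a saturated torus of order $2$ in $S^4$, and let $0\neq a\in\Rad$,
$b\in\K$, and $v\in\C$. If $4\{a,b\}+\partial_vu=0$, then $b\in\Rad$.
\end{proposition}

{\sl Proof.}
Write $a=\langle e,f\rangle$ and $b=\langle e',f\rangle$. Subtracting from $b$ a
multiple of $a$, we may assume that $e'\perp e$. Put
$$
A=e\wedge e', \ \ \ \ X=[\Omega,A], \ \ \ \ U=Xf+\partial_vf.
$$
The term $Xf$ is a known nonlocal symmetry of the harmonic map equation
\cite{DR}. We check that $U$ satisfies (\ref{U}).

The components of $\Omega f$ are solutions of $L\psi=0$, by Lemma
\ref{conservation} applied to the components of $f$. The components of
$\Omega Af=b\,\Omega e-a\,\Omega e'$ are the functions on the left of (\ref{W}).
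Hence $LU=(4\{a,b\}+\partial_vu)f=0$.

The term $\partial_vf$ satisfies the three orthogonality conditions, because
$g_{00}$, $g_{11}$, and $g_{22}$ are constant. Since $X$ is skew-symmetric, for
the term $Xf$ it is enough to show that
\begin{equation}
\langle X_zf,f_z\rangle=\langle X_zf_z,f_{zz}\rangle=
\langle X_{zz}f,f_{zz}\rangle=0.
\label{three}
\end{equation}
We have $\Omega_z=-if_z\wedge f$ and $\Omega_{zz}=-if_{zz}\wedge f$, so that
$$
\Omega_zf=-if_z, \ \ \Omega_zf_z=\Omega_zf_{zz}=0, \ \
\Omega_{zz}f=-if_{zz}, \ \ \Omega_{zz}f_{zz}=ig_{22}f.
$$
Now (\ref{three}) follows from the identity
$\langle[S,A]p,q\rangle=\langle Aq,Sp\rangle-\langle Ap,Sq\rangle$, which holds
for skew-symmetric $S$ and $A$.

By Lemma \ref{rigid}, $U$ is periodic. By (\ref{periods}) and fullness,
$[P_{\gamma},A]=0$ for all $\gamma\in\Lambda$. Since $P_{\gamma}e=0$ and
$Ae=-|e|^2e'$, we get $P_{\gamma}e'=0$. Thus $b\in\Rad$.

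\subsection{Reduction to one variable}

\begin{theorem}
\label{two}
A saturated torus of order $2$ and index $2$ in $S^4$ has area at least
$4\pi^2/\sqrt{3}$.
\end{theorem}

We do not claim that such tori exist.

{\sl Proof.}
By Lemma \ref{radical}, the radical is spanned by one function $a$. By Lemma
\ref{generic} and Theorem \ref{parity}, its mass form is nonnegative. Let $\K'$ be
a complement to $\Rad$ in $\K$. By Proposition \ref{moutard} and (\ref{shift}),
the mapping
$$
\K'\oplus\C\ni(b,v)\mapsto V_b+\partial_vf
$$
satisfies the assumptions of Lemma \ref{count}. Indeed, its domain has real
dimension $6$, while $(n+1)(k-1)=5$. So $4\{a,b\}+\partial_vu=0$ for some
$(b,v)\neq(0,0)$. By Proposition \ref{independent}, $b=0$. Thus
$\partial_vu=0$ for some $v\neq 0$.

The potential is not constant, since a constant positive potential has even
nullity. Hence the lines parallel to $v$ are closed in $T^2$. After a linear
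change of the conformal parameter we may assume that $\Lambda$ is generated by
$2\pi$ and $x_0+iT$ with $T>0$, and that
$$
u=2\rho(y)^2, \ \ \ \ |f_x|=|f_y|=\rho(y).
$$

Translations in $x$ define an action of the circle on the five-dimensional space
$\K$. Its fixed subspace has odd dimension and consists of solutions of
\begin{equation}
\phi''+2\rho^2\phi=0.
\label{ode}
\end{equation}
So it is one-dimensional. Therefore the mean value of $f$ with respect to $x$
equals $\phi(y)e$, where $e$ is a unit vector and $\phi$ is a nonzero
$T$-periodic solution of (\ref{ode}).

The Wirtinger inequality on the circles $y={\rm const}$ gives
$1-\phi^2\leq\rho^2$, and $|f_y|=\rho$ gives $\phi'^2\leq\rho^2$. Hence
$$
\phi'^2\leq\rho^2\phi'^2+\phi^2\phi'^2\leq\rho^2(\phi'^2+\phi^2).
$$
So the argument $\theta$ of the nonvanishing function $\phi'+i\sqrt{3}\,\phi$
satisfies
$$
0<\theta'=\sqrt{3}\,\frac{\phi'^2+2\rho^2\phi^2}{\phi'^2+3\phi^2}
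\leq\sqrt{3}\,\rho^2.
$$
Over a period $\theta$ increases by at least $2\pi$. Thus the area, which equals
$2\pi\int_0^T\rho^2dy$, is at least $4\pi^2/\sqrt{3}$.

\section{Tori of least area}

\subsection{Minimal tori in $S^n$}

\begin{theorem}
\label{main}
Let $f:T^2\to S^n$ be a minimal torus, possibly with branch points. Then either
$f$ is an embedding onto a Clifford torus in a great three-sphere, and its area is
$2\pi^2$, or its area is greater than $19.77>2\pi^2$.
\end{theorem}

{\sl Proof.}
Assume that the area is at most $19.77$. This is less than $8\pi$, so $f$ is an
embedding without branch points. Passing to a great subsphere, we may assume that
$f$ is full. Then $n\geq 3$, and for $n=3$ the torus is the Clifford torus by the
Brendle theorem. Let $n\geq 4$, so that $\nu\geq 5$. We shall arrive at a
contradiction.

Suppose that $k=1$. By Corollary \ref{flat}, $u$ is constant. It equals $|p|^2$,
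where $p$ is a shortest nonzero vector of $\Lambda^{\ast}$, and $\nu$ is the number
of such vectors. A plane lattice with more than four shortest vectors is
hexagonal. So the area is
$$
\frac{|p|^2}{2}\cdot\frac{4\pi^2}{\frac{\sqrt{3}}{2}|p|^2}=
\frac{4\pi^2}{\sqrt{3}}>19.77.
$$

Hence $k\geq 2$. By Theorem \ref{eight}, $k+\nu\leq 7$. Therefore $k=2$, $\nu=5$,
$n=4$, and the torus is saturated. If it has order $2$, then its area is at least
$4\pi^2/\sqrt{3}$ by Theorem \ref{two}, which is again impossible.

There remains the superminimal case $g_{22}\equiv 0$. The complexified normal
bundle is the sum of two isotropic line bundles, and the normal part of $f_{zz}$
is isotropic. By analyticity it lies everywhere in the same one of these bundles.
The Gauss and Ricci equations then give $K^{\perp}=\pm(1-K)$ with a fixed sign,
where $K$ and $K^{\perp}$ are the Gaussian and the normal curvatures. By the
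Gauss--Bonnet theorem, the Euler number of the normal bundle is
$\pm\Area/2\pi\neq 0$. But for an embedded oriented surface in $S^4$ this number
is the homological self-intersection, which is zero.
This last contradiction completes the proof.

\subsection{Minimal Legendrian tori in $S^5$}

Let $J$ be the complex structure of $\R^6=\C^3$, extended linearly to the
complexification of $\R^6$. A torus $f:T^2\to S^5$ is {\it Legendrian} if
$\langle Jf,df\rangle=0$. The cones over minimal Legendrian tori are, up to
unitary transformations, exactly the special Lagrangian cones over tori
(see \cite{Ha}).

For a minimal Legendrian torus the vectors $f,f_z,f_{\bar{z}}$ and their images
under $J$ form a frame. Expanding in this frame we find
\begin{equation}
f_{zz}=\frac{u_z}{u}f_z+\frac{4\Psi}{u}Jf_{\bar{z}}, \ \ \ \
\Psi=\langle f_{zz},Jf_z\rangle.
\label{cubic}
\end{equation}
By (\ref{basic}), $\Psi$ is holomorphic and hence constant. It is not zero,
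because a torus is not totally geodesic in $S^5$. By (\ref{cubic}), the vectors
$f_{zz}$ and $f_{zzz}+\Psi Jf$ lie in the span of $f_z$ and $Jf_{\bar{z}}$. This
span is isotropic and orthogonal to $Jf$. So $g_{22}=0$ and $g_{33}=\Psi^2$. We
see that the torus has order $3$, and in particular it is full.

\begin{theorem}
\label{legendre}
The area of a minimal Legendrian torus in $S^5$ is at least $4\pi^2/\sqrt{3}$.
Equality holds only for an embedding whose image is the equilateral torus, up to a
unitary transformation.
\end{theorem}

{\sl Proof.}
First let $u$ be constant. The Gauss equation expresses $|\Psi|$ through $u$. So
after a linear change of $z$ the constants $u$ and $\Psi$ are those of the
equilateral torus. The equations (\ref{basic}) and (\ref{cubic}) determine $f$ up
to a unitary transformation. Hence $f$ is a finite covering of a unitary image of
the equilateral torus, and the theorem holds in this case.

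Now let $u$ be nonconstant. Then $k\geq 2$ by Corollary \ref{flat}, and
$\nu\geq 6$. If $\nu=6$, the torus is saturated and $\Rad=0$ by Lemma
\ref{radical}. By Lemma \ref{generic} and Theorem \ref{parity}, the index is then
odd, and $k\geq 3$. So in all cases
$$
k+\nu\geq 9.
$$

Next we use the known eigenfunctions which come from the moment map \cite{Ha}.
For $A\in su(3)$ put $\mu_A=\langle JAf,f\rangle$. If $e_1,e_2$ is an orthonormal
tangent basis, then $f,e_1,e_2$ is a unitary basis of $\C^3$. Since $A$ is
traceless,
$$
\Delta_{\Sigma}\mu_A=-4\mu_A+2\sum_j\langle JAe_j,e_j\rangle=-6\mu_A.
$$
If $\mu_A\equiv 0$, then $Af$ is orthogonal to $f,Jf,Je_1$, and $Je_2$. So it is a
Killing field of the torus, and therefore $Af=\partial_vf$ with a constant $v$
such that $\partial_vu=0$. By fullness $v$ determines $A$, and since $u$ is not
constant such $v$ form a space of dimension at most one. Hence the eigenvalue $6$
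has multiplicity at least $7$.

Apply Proposition \ref{heat} with $e^{-2t}=q=2/5$. We have
$$
Z(t)\geq 1+8q+7q^3=4.648, \ \ \ \ 1+3q+5q^3+7q^6+9q^{10}+\dots<2.55.
$$
So the area is greater than $4\pi\cdot 4.648/2.55>22.9>4\pi^2/\sqrt{3}$.
The proof is complete.

Give $\C P^2$ the metric for which the Hopf mapping $S^5\to\C P^2$ is a
Riemannian submersion. The Clifford torus in $\C P^2$ is the image of the
equilateral torus, which covers it three times.

\begin{corollary}
The area of an immersed minimal Lagrangian torus in $\C P^2$ is at least
$4\pi^2/(3\sqrt{3})$, with equality only for tori congruent to the Clifford torus.
\end{corollary}

{\sl Proof.}
The universal covering of the torus has a horizontal lift $f$, which is minimal
and Legendrian. The deck transformations multiply $f$ by complex numbers. By
minimality the argument of $\det_{\C}(f,f_x,f_y)$ is constant, so these numbers
are cube roots of unity. Hence the lift closes up on a covering with one or three
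sheets, and we apply Theorem \ref{legendre} to it.

\end{document}
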